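\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\A{\mathbb A}\def\PP{\mathbb P}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cH{\mathcal H}\def\cL{\mathcal L}\def\cP{\mathcal P}\def\cS{\mathcal S}\def\cU{\mathcal U}
\def\cX{\mathcal X}\def\tG{\widetilde\cG}\def\tP{\widetilde\cP}
\def\la{\lambda}\def\La{\Lambda}\def\ep{\epsilon}\def\ga{\gamma}\def\Si{\Sigma}
\def\pH{{}^p\!H}
\DeclareMathOperator{\eu}{eu}\DeclareMathOperator{\mult}{mult}\DeclareMathOperator{\Link}{Link}
\DeclareMathOperator{\Supp}{Supp}\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\tr}{tr}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
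\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Example}[Lemma]{Example}

\title[Fast cycles bound the Milnor number]{Fast cycles bound the Milnor number: finiteness of hypersurface singularities with a given inner Lipschitz type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32S25; Secondary 14B05, 32S60, 51F30}
\keywords{Lipschitz geometry of singularities, inner metric, fast cycles, Milnor number, exotic Lipschitz structures}

\begin{document}

\begin{abstract}
Let $X\subset(\C^{n+1},o)$, $n\ge2$, be an isolated hypersurface singularity. We prove that the inner bi-Lipschitz type of $X$ bounds its multiplicity and its Milnor number. Hence the inner metric determines $X$ up to finitely many embedded topological types, and even finitely many ambient Lipschitz types. No weights or non-degeneracy conditions are assumed, and the homeomorphisms need not be subanalytic.

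The main tool is a perverse sheaf on the inner tangent cone, which collects the fast cycles of $X$. The topological type of this sheaf already bounds the multiplicity.

As applications:
\begin{itemize}
\item every infinite collection of embedded topological types with spherical links gives infinitely many exotic Lipschitz structures on $(\R^{2n},o)$;
\item a given manifold is the link of only finitely many types of inner metrically conical hypersurface germs.
\end{itemize}
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

\subsection{} Let $X=V(f)\subset(\C^{n+1},o)$ be a germ with an isolated singularity. As a topological space it is the cone over $\Link[X]$. For $n\ge3$ this says very little about $X$. The link can be a sphere while the multiplicity and the Milnor number $\mu(X)$ are arbitrarily large, \cite{Brieskorn}.

The next intrinsic structure on $X$ is the inner metric, given by the lengths of paths in $X$. Inner bi-Lipschitz equivalence is the weakest of the three Lipschitz equivalences (inner, outer, ambient). How much of the singularity does it retain?

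For curves it retains only the number of branches. Normal surface germs need not be inner metrically conical (IMC), \cite{BF}, and their inner types were classified in \cite{BNP}. For surfaces in $\C^3$ the link itself bounds the multiplicity, \cite{Laufer}.

In higher dimensions the known results concern particular classes of germs. Neumann used separating sets to obtain infinitely many inner types on germs of topological manifolds, see the appendix to \cite{BFGO}. Kerner and Mendes \cite{KM} introduced fast cycles of all dimensions and constructed them on perturbations of weighted-homogeneous germs. In this way they obtained countable families of exotic Lipschitz structures. They also detect fast loops by discriminants, \cite{KM2}.

The stronger equivalences are not well understood either. The outer type determines the exponents of a Brieskorn--Pham germ, \cite{FMS}. The ambient type determines the multiplicity for $n\le3$, \cite{Sampaio26}. On the other hand, even the outer type does not determine the embedded topological type, \cite{NP}. So for the inner metric one can hope, in general, only for a finite ambiguity. We prove that the ambiguity is always finite.

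\subsection{The sheaf of fast cycles} Rescale $X$ by $t^{-1}$ and let $t\to0$. After normalizing this family one gets a finite covering $T$ of the punctured tangent cone. The cycles of $X$ that shrink faster than linearly, in the direction $y\in T$, are recorded by the stalk at $y$ of a perverse sheaf $\Psi$.

\smallskip\noindent{\bf Proposition \ref{Thm.Invariance}.} {\em The pair $(T,\Psi)$, up to homeomorphism, is an inner bi-Lipschitz invariant of $X$.}\smallskip

This pair records neither the vanishing rates nor the $\C^*$-action on $T$.

\subsection{The main results} Let $n\ge2$, and let $\mu'(X)$ be the Milnor number of the generic hyperplane section.

\smallskip\noindent{\bf Theorem \ref{Thm.Multiplicity}.} {\em The numbers $\mult(X)$ and $\mu'(X)$ are bounded by a constant that depends only on the homeomorphism class of $(T,\Psi)$.}

\smallskip\noindent{\bf Theorem \ref{Thm.Main}.} {\em The Milnor number is bounded on each inner bi-Lipschitz class of isolated hypersurface singularities of dimension $n\ge2$. Each class contains only finitely many ambient bi-Lipschitz types, and hence finitely many embedded topological types.}\smallskip

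By Mostowski's theorem \cite{Mostowski}, germs with bounded Milnor number have finitely many Lipschitz types. Theorem \ref{Thm.Main} is the converse, for the weakest equivalence. The conclusion fails for curves, for non-normal hypersurfaces, and for normal germs of arbitrary codimension, see Example \ref{Ex.Sharpness}.

\subsection{Applications} Exotic structures no longer require special constructions.

\smallskip\noindent{\bf Corollary \ref{Thm.Exotic}.} {\em Let $X_1,X_2,\dots\subset(\C^{n+1},o)$ be isolated hypersurface singularities, homeomorphic to $(\R^{2n},o)$, with pairwise distinct embedded topological types, $n\ge3$. Then each inner Lipschitz type occurs in this sequence only finitely many times.}

\smallskip\noindent{\bf Corollary \ref{Thm.IMC}.} {\em Fix a closed manifold $L$ of dimension $2n-1\ge3$. The IMC isolated hypersurface singularities with link diffeomorphic to $L$ have finitely many embedded topological types.}

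\subsection{} We outline the proof. Let $q\ge\mult(X)$ be the largest exponent for which the level sets $f=c\,t^q$ still change with $c$, away from finitely many directions. These level sets define a subquotient $\cP$ of the direct image of $\Psi$. A L\^e--Greuel type computation shows that the Euler characteristic of $\cP$ is at least $q$ minus a constant.

The main difficulty is to bound this Euler characteristic from above. It is computed modulo the $\C^*$-action, whose isotropy is invisible to the inner metric. We split $\cP$ by the eigenvalues of the action and prove the lower bound for each eigenvalue separately. Then we show that at least one eigenvalue is controlled by the topology of $(T,\Psi)$.

The direct image of $\Psi$ is Verdier's specialization, \cite{Verdier}. Its invariance is proved by the usual rescaling argument, cf.\ \cite{BL}, \cite{Sampaio16}. It is close in spirit to the moderately discontinuous homology of \cite{MD}. The exponent $q$ is one of Teissier's polar invariants, \cite{Teissier77}. Euler characteristics of projectivized cones have been used before to control the degree, see \cite{Sampaio26} and the references there.

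We prove a bound on the multiplicity, not its invariance. The case of complete intersections is left open, because \S\ref{Sec.Basics}.iii needs a smooth ambient space.

\section{Notations, conventions, preliminaries}

\subsection{}\label{Sec.Basics}
\begin{enumerate}[\bf i.]
\item Put $\A:=\C^{n+1}$ and $\A^*:=\A\setminus o$, with $n\ge2$. The germ $X=V(f)$ has an isolated singularity of multiplicity $d\ge2$. By finite determinacy we take for $f$ a polynomial such that $o$ is the only singular point of $V(f)$. Homeomorphisms of germs preserve the base point. The inner distance from $x$ to $o$ is comparable to $|x|$.

\item Intersect an algebraic set with a ball of radius $\ep$. Each connected component of the intersection has inner diameter at most $C\ep$. Here $C$ depends only on the ambient dimension and on the degrees of the equations, \cite{DK}.

\item Let $B\subset\C^k$, $k\ge1$, be an open ball and let $g$ be a polynomial. Then $B\cap\{|g|<R\}$ is a Runge open set. Hence its cohomology with complex coefficients vanishes in degrees $\ge k$ (Serre), see \cite[\S2.7]{Hormander}.

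\item Unless stated otherwise, complexes are algebraically constructible with coefficients in $\C$. See \cite{BBD}, \cite{KS}, \cite{MS} for the standard facts. The nearby and vanishing cycle functors $\psi,\phi$ are shifted so as to preserve perversity.

For perverse sheaves, $[\cF]\le[\cF']$ means that each simple object occurs in $\cF$ at most as many times as in $\cF'$. We write $\chi(\cF)$ for the function $x\mapsto\chi(\cF_x)$, and $\int$ for the integral with respect to the Euler characteristic. On these functions both $Rg_*$ and $Rg_!$ act by integration over the fibres.

\item Let $N$ be a smooth variety, and let $Y\subset N\times\C^*_\tau$ be a closed subvariety that is smooth over $\C^*_\tau$. The microsupport $SS(\psi_\tau\C_Y)$ is the set of all limits, as $\tau\to0$, of covectors conormal to the fibres $Y_\tau\subset N$, \cite{Ginsburg}, \cite{BMM}.

\item Take a flat family over the $t$-line, with smooth fibres for $t\ne0$. Substitute $t=\tau^K$ and normalize. For sufficiently divisible $K$ the special fibre is reduced.

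Then the Milnor fibre of $\tau$ at each point of the special fibre is connected. Indeed, every further base change is still normal, so the complement of its special fibre is connected near each point. For a suitable base change the components of this complement correspond to those of the Milnor fibre. We always take such a $K$. Replacing it by a multiple changes neither the special fibre nor the nearby cycles.
\end{enumerate}

\subsection{Flows and eigenvalues}\label{Sec.Flows}
We let $\sigma\in\C^*$ act on $\A$ by $x\mapsto\sigma^Kx$. On any variety with a $\C^*$-action, {\em the flow} is the action of $\sigma=e^{2\pi i\theta/K}$, $\theta\in\R$. Denote by $\ell(y)$ the period of a point $y$. Thus all the periods on $\A^*$ are equal to $1$.

A complex is {\em monodromic} if its cohomology sheaves are locally constant along the orbits, \cite{Verdier}. Perverse subquotients of monodromic perverse sheaves are monodromic. Transport along the flow for the time $k$ is denoted by $z^k$. If the time-$k$ map is the identity, then $z^k$ is a functorial automorphism. In particular, a monodromic complex on $\A^*$ splits by the generalized eigenvalues of $z$, as $\cF=\oplus_\la\cF_\la$.

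Let $\pi:Y\to\A^*$ be finite and equivariant. Then $z$ permutes cyclically the points of each orbit lying over $x$. Therefore
\begin{equation}\label{Eq.Induction}
\big((\pi_*\cF)_\la\big)_x=\bigoplus_y\big(\text{generalized $\la^{\ell(y)}$-eigenspace of $z^{\ell(y)}$ on }\cF_y\big),
\end{equation}
where one takes a single point $y\in\pi^{-1}(x)$ from each orbit.

For a monodromic complex on $\A^*$ the function $\chi(\cF)$ descends to $\PP^n$. We put
\[\eu(\cF):=-\int_{\PP^n}\chi(\cF).\]

\section{The sheaf of fast cycles}

\subsection{Basic notions} Put $t=\tau^K$ and $X_t:=t^{-1}(X\setminus o)$. Let $\cX$ be the normalization of the closure of $\{f(\tau^Kx)=0,\ \tau\ne0\}$ in $\A^*\times\C_\tau$.

\begin{Definition}
The {\em punctured inner tangent cone} of $X$ is $T:=\cX\cap\{\tau=0\}$. The {\em sheaf of fast cycles} is the perverse sheaf $\Psi:=\psi_\tau(\C_\cX[n+1])$ on $T$.
\end{Definition}

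The action $(x,\tau)\mapsto(\sigma^Kx,\sigma^{-1}\tau)$ lifts to $\cX$. The projection $\pi:T\to\A^*$ is finite and equivariant, and $\Psi$ is monodromic. The automorphism $z^K$ is quasi-unipotent, by the monodromy theorem.

For $0<|t|\ll\ep\ll1$ the components of $X_t\cap B(x,\ep)$ are the Milnor fibres $F_y$, $y\in\pi^{-1}(x)$, see \S\ref{Sec.Basics}.vi. One has $\cH^i(\Psi)_y=H^{n+i}(F_y)$. By perversity, the support of $\cH^{-1}(\Psi)$ is a finite union of orbits. Choose a point $y$ on each of them and put
\begin{equation}\label{Eq.beta}
\beta:=\sum_y\dim H^{n-1}(F_y).
\end{equation}

\begin{Proposition}\label{Thm.Invariance}
An inner bi-Lipschitz homeomorphism $\varphi:X\to X'$ induces a homeomorphism $h:T\to T'$ with $h^*\Psi'\cong\Psi$.
\end{Proposition}
\begin{proof}
Let $\tau_k\to0^+$, and let the points $p_k,p'_k\in X_{t_k}$ converge in $\cX$ to $y,y'\in T$. We claim:
\begin{equation}\label{Eq.Distance}
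\text{the inner distance in $X_{t_k}$ between $p_k$ and $p'_k$ tends to $0$}\iff y=y'.
\end{equation}
If the distance tends to zero, then $\pi(y)=\pi(y')=:x$, and $p_k,p'_k$ eventually lie in one component of $X_{t_k}\cap B(x,\ep)$. Hence $y=y'$. The converse follows from \S\ref{Sec.Basics}.ii.

The maps $\varphi_k(x):=t_k^{-1}\varphi(t_kx)$ are uniformly inner bi-Lipschitz, and $|\varphi_k(x)|$ is uniformly comparable to $|x|$. Pass to a subsequence for which their graphs converge to a closed subset of $T\times T'$. This subset is proper and surjective over each factor. By \eqref{Eq.Distance} it is the graph of a homeomorphism $h$.

Put $Y:=T\cup\bigcup_kX_{t_k}\subset\cX$, and define $Y'$ similarly. The maps $h$ and $\varphi_k$ glue to a homeomorphism between neighborhoods of $T\subset Y$ and $T'\subset Y'$. Let $\jmath:Y\setminus T\to Y$ be the inclusion. The complex $(R\jmath_*\C)|_T[n]$ is a module over the ring $R:=\prod_k\C/\bigoplus_k\C$. The restriction morphism from $\Psi\otimes R$ to this complex is an isomorphism on stalks. Hence $h^*\Psi'\otimes R\cong\Psi\otimes R$.

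Now tensor with a residue field of $R$. This field is an ultrapower of $\C$, so it is abstractly isomorphic to $\C$. As $\Psi$ and $\Psi'$ are defined over $\Q$, the statement follows.
\end{proof}

From now on we call a quantity {\em bounded} if its absolute value is at most a constant depending only on the homeomorphism class of $(T,\Psi)$. For example, $\beta$ is bounded.

\subsection{Composition factors and canonical strata}\label{Sec.Strata}
A finite collection of constructible complexes on $T$ defines a partition of $T$, as follows. Take the largest open subset on which their cohomology sheaves, and the rational local homology sheaves of $T$, are locally constant. It is Zariski open and dense. Repeat with its complement. The connected components of the resulting pieces are the {\em canonical strata}. They are locally closed subvarieties and rational homology manifolds, and their definition is purely topological.

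Let $\cS_1,\dots,\cS_r$ be the composition factors of $\Psi$, with repetitions. They depend only on the homeomorphism class of $(T,\Psi)$. To see this, identify $T$ with $T'$ by $h$, and consider the complexes that are constructible for both algebraic structures. Their canonical strata are algebraic for both structures. So this class of complexes is stable under ordinary truncations, and under direct and inverse images for inclusions of locally closed unions of such strata.

By the gluing construction, \cite[\S1.4, \S2.1]{BBD}, the perverse truncations and intermediate extensions of these complexes are then the same for both structures. An irreducible local system on a canonical stratum stays irreducible on Zariski open subsets, because the stratum is locally irreducible. Thus its intermediate extension is simple for both structures. Induction on the support gives a common composition series.

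Below, {\em a stratum} $M\subset T$ means a canonical stratum for $\cS_1,\dots,\cS_r$. The strata are $\C^*$-invariant. We denote by $\ell_M$ the period of the generic point of $M$.

\subsection{Three topological estimates} The $\C^*$-action is not a part of the topological data. Nevertheless, some numbers defined by the action are bounded.

\begin{Lemma}\label{Thm.Estimates}\leavevmode
\begin{enumerate}[\rm 1.]
\item Let $\cF$ be a perverse sheaf on $\A^*$ with $[\cF]\le[(\pi_*\Psi)_1]+[\C_{\A^*}[n+1]]$. Then $\eu(\cF)$ is bounded.
\item The number $\eu((\pi_*\cS_i)_\la)$ is bounded, uniformly for all $\la$ of prime power order.
\item Suppose the circle orbits on a stratum $M$ are non-zero in $H_1(M,\Q)$. Then $\frac1{\ell_M}\int_{M/\C^*}\ell$ is bounded.
\end{enumerate}
\end{Lemma}
\begin{proof}
{\bf 1.} The direct image of a simple perverse sheaf under a finite map is semisimple. So the semisimplification $\cF^{ss}$ is a direct summand of $\C_{\A^*}[n+1]\oplus\bigoplus_i\pi_*\cS_i$. Hence $\dim H^*(\A^*,\cF^{ss})$ is bounded. As $z=1$ on $\cF^{ss}$, this sheaf descends to $\PP^n$, up to a shift. The Gysin sequence bounds the cohomology on $\PP^n$, by induction on the degree.

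\smallskip
{\bf 2.} Let $\la$ have order $p^k$. Let $\cL$ be the restriction of a cohomology sheaf of $\cS_i$ to a stratum $M$. Let $m(y)$ be the multiplicity of the eigenvalue $\la^{\ell(y)}$ of $z^{\ell(y)}$ on $\cL_y$. By \eqref{Eq.Induction} it is enough to bound $\int_{M/\C^*}m$. On the simple object $\cS_i$ the automorphism $z^K$ is a scalar root of unity. Enlarging $K$, we assume that $z^K=1$ and $p^k\mid K$.

The monodromy group of $\cL$ consists of matrices over a finitely generated ring. Its elements of finite order therefore have finitely many characteristic polynomials. Let $e$ be a common multiple of their orders. Reduction modulo a suitable maximal ideal gives a finite quotient $G$ of this group, such that the trace of an element of finite order is determined by its image in $G$. Let $\hat M\to M$ be the corresponding $G$-covering. The choice of $e,G,\hat M$ does not involve the flow. The flow lifts to $\hat M$ and commutes with $G$.

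Take $\hat y\in\hat M$ over $y$. The group $I_y:=\ell(y)\Z/K\Z$ acts on $\hat y$ through a homomorphism $I_y\to G$. Its image $H(\hat y)$ is cyclic, and is the stabilizer in $G$ of the orbit of $\hat y$. The number $m(y)$ is the average of $\la^{-i}\tr(z^i|\cL_y)$ over $i\in I_y$.

Let $\omega$ generate the $p$-part of $\Z/K\Z$, and let $p^j$ be the exact power of $p$ dividing $\ell(y)$. Then $p^j\omega$ generates the $p$-part of $I_y$. There are three possibilities.
\begin{itemize}
\item If $j\ge k$, then $m(y)$ depends only on $H(\hat y)$.
\item If $j<k-\log_2e$, then $m(y)=0$.
\item Otherwise $m(y)$ depends only on $j$, on $H(\hat y)$, and on the image of $p^j\omega$ in $G$.
\end{itemize}
Thus, as a function on $\hat M/\C^*$, $m$ is constant on the atoms of the Boolean algebra generated by the fixed sets $(Y/\C^*)^h$. Here either $Y=\hat M$ and $h\in G$, or
\[Y=\{\hat y\ |\ (p^j\omega)\cdot\hat y=g\cdot\hat y\},\qquad \max(0,k-\log_2e)\le j\le k,\]
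where $g\in G$ has $p$-power order and $h$ commutes with $g$. The number of these sets is bounded. A non-empty intersection of them is again of this form.

Each $Y$ is the fixed set of a cyclic $p$-group. By Smith's inequality \cite[Ch.~III]{Bredon},
\[\dim H_c^*(Y,\Q)\le\dim H_c^*(Y,\mathbb F_p)\le\dim H_c^*(\hat M,\mathbb F_p).\]
The right-hand side is bounded independently of $p$. The rational Gysin sequence bounds $\dim H^*_c(Y/\C^*,\Q)$. The Lefschetz formula for $h$ then bounds $\chi((Y/\C^*)^h)$. By inclusion-exclusion, the number
\[\int_{M/\C^*}m=\frac1{|G|}\int_{\hat M/\C^*}|H|\cdot m\]
is bounded.

\smallskip
{\bf 3.} Fix a basis of $H^1(M,\Z)$, independently of the flow. One of its elements takes a value $k\ne0$ on the generic circle orbit. Let $\tilde M\to M$ be the infinite cyclic covering defined by this element. The universal covering group $\C$ of $\C^*$ acts on $\tilde M$ freely and properly. The map $\tilde M/\C\to M/\C^*$ is a finite branched covering, with $|k|\ell(y)/\ell_M$ points over the orbit of $y$. Hence
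\[\chi_c(\tilde M)=\frac{|k|}{\ell_M}\int_{M/\C^*}\ell .\]
There are finitely many choices of $\tilde M$, and $|k|\ge1$.
\end{proof}

\section{Bounding the singularity by its fast cycles}

\subsection{The critical exponent}\label{Sec.Exponent}
Let $\mathfrak m$ be the maximal ideal and $J$ the Jacobian ideal of $f$. Take the normalized blow-up of $\mathfrak mJ$. Each exceptional divisor $E$ maps to $\PP^n$. Define
\[q:=1+\max_E\frac{\mathrm{ord}_E(J)}{\mathrm{ord}_E(\mathfrak m)},\]
where $E$ runs over the divisors whose image has positive dimension. The divisor dominating $\PP^n$ gives $q\ge d$. The other divisors, those mapped to points, define a finite union of punctured lines $\Si\subset\A^*$.

Write $q=a/b$ in lowest terms, take $K$ divisible by $b$, and put
\[g_\tau(x):=t^{-q}f(tx),\qquad t=\tau^K.\]
Let $Y\subset\A\times\C_c\times\C^*_\tau$ be the graph $\{c=g_\tau(x)\}$, and define the perverse sheaf
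\[\cG:=\psi_\tau(\C_Y[n+2])\quad\text{on }\A\times\C_c.\]
It is monodromic for the action $(x,c)\mapsto(\sigma^Kx,\sigma^{Kq}c)$. Fix a $\C^*$-invariant Whitney stratification adapted to $\cG$, in which $\{c=0\}$ and $\{x=o\}$ are unions of strata.

Write covectors as $\xi+\ga\,dc$. By \S\ref{Sec.Basics}.v, the set $SS(\cG)$ consists of the limits of multiples of $dc-dg_\tau$. It has two properties.
\begin{enumerate}
\item[\bf (A)] Over $\A^*\setminus\Si$, a covector in $SS(\cG)$ with $\xi=0$ has $\ga=0$. Indeed, by the definition of $q$, the norm $|dg_\tau|=|t|^{1-q}|\nabla f(tx)|$ is locally bounded away from zero there.
\item[\bf (B)] Covectors with $\ga\ne0$ occur over infinitely many lines of $\A^*$. Indeed, take an arc through a generic point of a divisor $E$ realizing the maximum. Along this arc $|\nabla f|=O(|x|^{q-1})$, and hence $|f|=O(|x|^q)$. So both $g_\tau$ and $dg_\tau$ stay bounded at the rescaled points.
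\end{enumerate}

The automorphism $z^b$ acts on $\cG$. Let $\cG=\oplus_\nu\cG_\nu$ be the decomposition by its generalized eigenvalues. By (A), over $\A^*$ the sheaf $\phi_c\cG$ is supported on $\Si$. Choose a point $x$ on each line of $\Si$ and put $\delta_\nu:=\sum_x\dim(\phi_c\cG_\nu)_x$. Finally, define on $\A^*$ the complex
\[\cE:=\cG|_{c=0}[-1].\]

\begin{Lemma}\label{Thm.Tube}
The complex $\cE$ is a perverse subsheaf of $\pi_*\Psi$. Moreover, $\delta_\nu\le b\beta$ for all $\nu$.
\end{Lemma}
\begin{proof}
Fix $x\in\A^*$. Let $B$ be a small closed ball centered at $x$, inside an affine hyperplane that does not contain $o$. This hyperplane is transversal to the orbits, so the stalks can be computed in it. For $0<|\tau|\ll\eta\ll\mathrm{radius}(B)$ consider the tube $N:=B\cap\{|g_\tau|\le\eta\}$. Then $\cH^i(\cE)_x=H^{n+i}(N)$. Restriction to the fibre $g_\tau=0$ defines the morphism $\cE\to\pi_*\Psi$.

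The sphere $\partial B$ avoids $\Si$ and is transversal to the strata in $\{c=0\}$. So by (A), the map $g_\tau|_{\partial B}$ is a submersion over the disc $|c|\le\eta$. Hence $g_\tau$ has finitely many critical points in $N$. It has none if $x\notin\Si$. The value $\eta$ is regular. The value $0$ is regular too, by Whitney's condition (b) for $(X\setminus o,o)$.

Thus $N$ is obtained from either of these two fibres by attaching $n$-cells, whose number is the sum of the Milnor numbers of the critical points. Therefore the cone of $\cE\to\pi_*\Psi$ is a local system on $\Si$ placed in degree $-1$, which is perverse. So $\cE$ lies in perverse degrees $0,1$, and $\pH^0\cE$ injects into $\pi_*\Psi$. The sheaf $\pH^1\cE$ is supported on $\Si$, with the stalk $H^n(N)$. This stalk vanishes by \S\ref{Sec.Basics}.iii. The first claim follows.

As $n\ge2$, each component $N_y$ of $N$ contains exactly one component $F_y$ of the zero fibre. As $H_n(N_y,\C)=0$, the number of cells attached in $N_y$ is at most $\dim H^{n-1}(F_y)$. The stalk of $\phi_c\cG$ at $x$ is
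\[\bigoplus_{y\in\pi^{-1}(x)}H^n\big(N_y,\ N_y\cap g_\tau^{-1}(\eta)\big).\]
The operator $z^b$ permutes these summands in the way it permutes the points $y$. Each cycle of this permutation contributes to a given eigenvalue at most the dimension of one summand. Each orbit in $T$ gives at most $b$ such cycles. By \eqref{Eq.beta} we get $\delta_\nu\le b\beta$.
\end{proof}

\subsection{A subquotient of the sheaf of fast cycles}\label{Sec.P}
Let $\pr:\A^*\times\C\to\A^*$ be the projection, and let $\jmath$ be the inclusion of $\{c\ne0\}$. Put
\[\Pi(\cF):=R\pr_*\jmath_!\jmath^*\cF,\qquad \cP:=\Pi(\cG),\qquad \cU:=R\pr_*\cG[-1].\]
There is a distinguished triangle $\cU\to\cE\to\cP\to$.

The functor $\Pi$ is exact on perverse sheaves. This is well known, cf.\ \cite{Nori}, and the argument is short. As $\pr$ is affine with one-dimensional fibres, $\Pi(\cF)$ lies in perverse degrees $-1,0$. Put $\cB:=\pH^{-1}\Pi(\cF)$. Then $\pr^*\cB[1]$ is a subobject of $\jmath_!\jmath^*\cF$, \cite[\S4.2.6]{BBD}. The functor $\jmath_!\jmath^*$ is exact, so $\jmath_!\jmath^*\pr^*\cB[1]\to\pr^*\cB[1]$ is injective. But the kernel of this map is $\cB$, placed on $\{c=0\}$. Thus $\cB=0$.

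Let $\La$ be the set of eigenvalues $\la$ for which $\dim\Supp\cP_\la\ge2$.

\begin{Lemma}\label{Thm.Subquotient}\leavevmode
\begin{enumerate}[\rm 1.]
\item The set $\La$ is not empty.
\item If $q=d$, then $\cP=\cP_1$ and $[\cP]=[\cE]+[\C_{\A^*}[n+1]]$.
\item If $q>d$, then $\cU\subseteq\cE\subseteq\pi_*\Psi$ are perverse sheaves, and $\cP=\cE/\cU$.
\end{enumerate}
\end{Lemma}
\begin{proof}
{\bf 1.} Some composition factor $\cF$ of $\cG$ has property (B). Let $C$ be the closure of $\pr(\Supp\cF)$, so that $\dim C\ge2$. Suppose $\Pi(\cF)$ vanishes at the generic point $x\in C$. Up to a shift, $\cF|_{x\times\C}$ is perverse, and the rank of $\Pi(\cF)_x$ is the total dimension of its vanishing cycles at the points $c\ne0$. At $c=0$ there are no vanishing cycles, by (A). So $\cF|_{x\times\C}$ is constant.

Being simple, $\cF$ is then a shifted pull-back from $\A^*$. This contradicts (B). Hence $\Pi(\cF)$, which is a subquotient of $\cP$, has support of dimension at least $2$.

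{\bf 2.} In this case $\cG$ is the shifted constant sheaf on the graph of the initial form $f_d$. So $\cP$ is the extension by zero of $\C[n+1]$ from $\{f_d\ne0\}$.

{\bf 3.} By the triangle and Lemma \ref{Thm.Tube}, it is enough to prove that $\pH^1\cU=0$. Its support lies in $V(f_d)$. Suppose this support is non-empty, of dimension $w\le n$. Then $\cH^{1-w}(\cU)_x\ne0$ at a generic point $x$ of a component of dimension $w$.

By generic base change this stalk can be computed in a generic affine slice through $x$, of dimension $k:=n+1-w\ge1$. It equals $H^k(B\cap\{|g_\tau|<R\})$, where $B$ is a small ball in the slice, $R$ is large, and then $\tau$ is small. This group vanishes by \S\ref{Sec.Basics}.iii, a contradiction.
\end{proof}

\subsection{The lower bound}

\begin{Proposition}\label{Thm.Growth}
For every $\la\in\La$ one has $\eu(\cP_\la)\ge q-2-\beta$.
\end{Proposition}
\begin{proof}
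In Step 1 we write the Euler characteristic as an alternating sum over a generic flag. In Step 2 we show that the terms of this sum grow geometrically. In Step 3 we separate the eigenvalue $\la$. Put $\nu:=\la^b$ and $\cF:=\cG_\nu$.

\smallskip\noindent{\bf Step 1.} Take generic linear coordinates $x_0,\dots,x_n$. For $0\le j\le n$ put
\[L_j:=\{x_j=\dots=x_n=0\},\qquad L_{n+1}:=\A,\qquad A_j:=L_{j+1}\cap\{x_j=1\}.\]
Thus $\PP^n=\coprod_jA_j$, and $L_n\cap\Si=\varnothing$. Off the axis $\{x=o\}$, each $L_j\times\C$ is transversal to all the strata.

Define perverse sheaves on $L_j\times\C$ by $\cF_{n+1}:=\cF$ and $\cF_j:=\psi_{x_j}\cF_{j+1}$. Off the axis, $\cF_j$ is the restriction of $\cF[j-n-1]$. Therefore
\begin{equation}\label{Eq.Alternating}
\eu(\Pi\cF)=\sum_{j=0}^n(-1)^{n-j}u_j,\qquad\text{where}\quad u_j:=-\int_{A_j\times\C^*}\chi(\cF_{j+1}).
\end{equation}

\noindent{\bf Step 2.} Put $v_j:=u_j$ for $j<n$, and $v_n:=u_n+\delta_\nu$. We claim:
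\begin{equation}\label{Eq.Growth}
v_j\ge0,\qquad v_{j+1}\ge(q-1)v_j .
\end{equation}
Fix $j\le n$, write $s:=x_j$, and consider the map $\Phi=(s,c):L_{j+1}\times\C\to\C^2$.

The map $(\Phi,|x|)$ is non-characteristic for $\cF_{j+1}$ at the points of $\Phi^{-1}(0)\setminus o$. Indeed, let $\xi+\ga\,dc\in SS(\cG)$ be a covector at such a point, whose restriction is a combination of $ds$, $dc$ and $d|x|$. The stratum through this point is a cone, and $\xi$ vanishes on it. So the coefficient of $d|x|$ is zero, and $\xi|_{L_j}=0$. Transversality gives $\xi=0$, and (A) gives $\ga=0$.

By compactness and homogeneity, the same holds on $\{|x|\ge1\}$ for all small $(s,c)$. Hence, near $0\in\C^2$, the complex $R\Phi_*\cF_{j+1}$ is the proper direct image from $\{|x|\le1\}$, \cite[Prop.~5.4.17]{KS}. It commutes with nearby and vanishing cycles, with no contribution from the boundary. Also, the critical locus of $\Phi$ with respect to $SS(\cF_{j+1})$ is finite over $\C^2$.

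Let $e(s,c)$ be the Euler characteristic function of $R\Phi_*\cF_{j+1}$, and let $e^\circ$ be its generic value. By homogeneity, $e=e^\circ$ outside the two axes and finitely many curves $c^b=\mathrm{const}\cdot s^a$.

The jump $e^\circ-e(1,c_0)$ is the dimension of the vanishing cycles of the function $c-c_0$, for the perverse sheaf $\cF_{j+1}|_{s=1}[-1]$. These vanishing cycles have finite support, so the jump is non-negative. The jumps at the points $c_0\ne0$ sum to $u_j$. The jump at $c_0=0$ is $\delta_\nu$ for $j=n$. For $j<n$ it is zero, by transversality and (A).

Thus $v_j\ge0$ is the total jump on the line $s=1$. As $\cF_j=\psi_s\cF_{j+1}$, this means that
\begin{equation}\label{Eq.vj}
v_j=\chi\big((\phi_c\cF_j)_o\big).
\end{equation}

Now let $j<n$, and put $m:=e^\circ-e(0,1)$. Near the origin, a curve $c^b=\mathrm{const}\cdot s^a$ meets the line $c=\eta$ in $a$ points. It meets each of the lines $s=\eta$ and $c+s=\eta$ in $b$ points, because $q>1$. Integrating $e$ over these lines gives
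\[\chi\big((\phi_c\cF_{j+1})_o\big)=e(0,0)-e^\circ+m+q\,v_j,\qquad
\chi\big((\phi_{c+s}\cF_{j+1})_o\big)=e(0,0)-e^\circ+m+v_j .\]
The origin is an isolated point of the support of the perverse sheaf $\phi_{c+s}\cF_{j+1}$, or lies outside it. So the second number is non-negative. The first number is $v_{j+1}$, by \eqref{Eq.vj}. This proves \eqref{Eq.Growth}.

As $q\ge2$, the sequence $v_j$ is non-decreasing. Then \eqref{Eq.Alternating} gives
\begin{equation}\label{Eq.Lower}
\eu(\Pi\cF)+\delta_\nu\ge v_n-v_{n-1}\ge(q-2)\,u_{n-1}.
\end{equation}

\noindent{\bf Step 3.} Factor $\pr$ through the map $(x,c)\mapsto(x,c^b)$. The operator $z$ acts on the direct image of $\cF$ under this map. Where $c\ne0$, the stalk of this direct image is a sum of $b$ stalks of $\cF$, and $z$ permutes them cyclically. So its $\la$-part has the dimension of one stalk. Integrating over $c^b\in\C^*$ we get
\[\chi(\cP_\la)=\tfrac1b\,\chi(\Pi\cF).\]
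In particular, the numbers $u_j/b=\pm\int_{A_j}\chi(\cP_\la)$ are integers.

Let $w:=\dim\Supp\cP_\la\ge2$. The space $A_{n+1-w}$ meets this support in a non-empty finite set. At these points $\cP_\la$ is concentrated in degree $-w$. Hence $u_{n+1-w}\ne0$, and \eqref{Eq.Growth} gives $u_{n-1}/b\ge1$. Now divide \eqref{Eq.Lower} by $b$ and apply Lemma \ref{Thm.Tube}.
\end{proof}

\subsection{The bound on the multiplicity}

\begin{Theorem}\label{Thm.Multiplicity}
The numbers $\mult(X)$ and $\mu'(X)$ are bounded by a constant that depends only on the homeomorphism class of $(T,\Psi)$.
\end{Theorem}
\begin{proof}
A generic hyperplane $H$ avoids $\Si$, so $|\nabla f|\ge\mathrm{const}\cdot|x|^{q-1}$ on $H$. The ideal $J|_H$ is integral over the Jacobian ideal of $f|_H$, \cite{Teissier73}. Hence $\mu'(X)\le(q-1)^n$. Also $\mult(X)\le q$. So it is enough to bound $q$.

By Proposition \ref{Thm.Growth}, it suffices to find one $\la\in\La$ for which $\eu(\cP_\la)$ is bounded from above. Step 1 treats the eigenvalue $1$. Step 2 lifts $\cP$ to the inner tangent cone, or to its quotient. Steps 3 and 4 treat the two remaining cases.

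\smallskip\noindent{\bf Step 1.} Suppose $1\in\La$. Then $\eu(\cP_1)$ is bounded, by Lemma \ref{Thm.Subquotient} and part 1 of Lemma \ref{Thm.Estimates}. This covers the case $q=d$. From now on $q>d$ and $1\notin\La$.

\smallskip\noindent{\bf Step 2.} Normalize the closure of the graph $Y$ of \S\ref{Sec.Exponent}, over $\A^*$. Let $Z$ be the special fibre, and let $\rho:Z\to\A^*$ be the projection. Let $\tG$ be the sheaf of nearby cycles on $Z$, whose direct image is $\cG$. The inclusions $X_t=\{g_\tau=0\}\subset Y_\tau$ induce a finite equivariant map $\iota:T\to Z$.

By \S\ref{Sec.Basics}.vi, the lowest cohomology sheaves of $\cU$ and $\pi_*\Psi$ are
\[\cA':=\cH^{-n}(\cU)=\rho_*\C_Z,\qquad\cA:=\cH^{-n}(\pi_*\Psi)=\pi_*\C_T .\]
Also $\cH^{-n}(\cE)=\cA$, since $\pi_*\Psi/\cE$ lies in degree $-1$. Lemma \ref{Thm.Subquotient} gives an exact sequence $0\to\cA'\to\cA\to\cH^{-n}(\cP)$. Its first map is the algebra homomorphism $\iota^*$. If $\cH^{-n}(\cP_\la)\ne0$, then $\dim\Supp\cP_\la\ge n\ge2$. Therefore
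\begin{equation}\label{Eq.Algebra}
\la\notin\La\quad\Longrightarrow\quad\cA_\la\subseteq\cA'.
\end{equation}

Let $\bar T$ be the quotient of $T$ by the time-one map of the flow. Let $T'$ be either $T$ or $\bar T$, and factor $\pi$ as $T\xrightarrow{\varpi}T'\xrightarrow{\pi'}\A^*$. Suppose that $\pi'_*\C_{T'}\subseteq\cA'$.

Take $w\in Z$ and $x=\rho(w)$. Evaluation at $w$ is a character of the algebra $\cA'_x$. This algebra contains the functions on the finite set $\pi'^{-1}(x)$, so the character selects a point $r(w)\in\pi'^{-1}(x)$. Idempotents extend to neighborhoods of $x$, so the map $r:Z\to T'$ is continuous. It is equivariant, and satisfies $\pi'r=\rho$ and $r\iota=\varpi$.

Repeat the constructions of $\cU$, $\cE$, $\cP$ with $r$ in place of $\rho$. In particular, put $\tP:=Rr_*\jmath_!\jmath^*\tG$. The functor $\pi'_*$ returns the original complexes and morphisms. As $\pi'$ is finite, constructibility, perversity and injectivity can all be checked after applying $\pi'_*$. Thus
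\begin{equation}\label{Eq.Lift}
\cP=\pi'_*\tP,\qquad\text{where $\tP$ is a perverse subquotient of }\varpi_*\Psi.
\end{equation}

\noindent{\bf Step 3.} Suppose some $\la\in\La$ has prime power order. As $1\notin\La$, we have $\cA_1\subseteq\cA'$. So \eqref{Eq.Lift} holds with $T'=\bar T$.

Each sheaf $(\varpi_*\cS_i)_\la$ on $\bar T$ is simple or zero. Indeed, it is an intermediate extension. Generically on the support, $\varpi$ is a cyclic covering, and a non-zero eigensummand pulls back to the irreducible local system of $\cS_i$.

Hence $[\cP_\la]$ is the sum of some of the classes $[(\pi_*\cS_i)_\la]$, $1\le i\le r$. By part 2 of Lemma \ref{Thm.Estimates}, $\eu(\cP_\la)$ is bounded.

\smallskip\noindent{\bf Step 4.} Suppose no element of $\La$ has prime power order. Each algebra $\cA_x$ is a product of algebras of functions on finite cyclic groups. So it is generated by $\cA_{1,x}$ and the subspaces $\cA_{\la,x}$ with $\la$ of prime power order. By \eqref{Eq.Algebra} we get $\cA'=\cA$, and \eqref{Eq.Lift} holds with $T'=T$.

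Thus $\tP$ is a subquotient of $\Psi$. Its cohomology sheaves are locally constant on each stratum $M$, and have bounded rank. Denote by $\chi_M$ the value of $\chi(\tP)$ on $M$.

{\em We claim: if $\chi_M\ne0$, then the circle orbits are non-zero in $H_1(M,\Q)$.} Put $R:=\C[[\ep]]$. Let $\mathcal J$ be the $R$-local system of rank one on $\C^*_c$, with monodromy $e^\ep$. Define
\[\tP_R:=Rr_*\jmath_!\big(\jmath^*\tG\otimes c^*\mathcal J\big).\]
This is a constructible complex of $R$-modules, and its derived reduction modulo $\ep$ is $\tP$. By Nakayama's lemma, applied to the generization maps between stalks, its cohomology sheaves are locally constant on $M$. As $\chi_M\ne0$, one of them has positive rank over $R$.

During the time $K$ the coordinate $c$ makes $Kq$ turns. So every eigenvalue of $z^K$ on this local system, over the fraction field of $R$, is a root of unity times $e^{\pm Kq\ep}$, with one fixed sign. Its determinant is therefore a character of $H_1(M,\Z)$ whose value on an orbit has infinite order. This proves the claim.

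Now compute $\sum_{\la\in\La}\eu(\cP_\la)$ by \eqref{Eq.Induction}, stratum by stratum.
\begin{itemize}
\item A stratum of dimension one is a single orbit. Its contribution to each $\eu(\cP_\la)$ is bounded.
\item Let $\dim M\ge2$ and $\tP|_M\ne0$. The eigenvalues of $z^{\ell_M}$ on the stalks of $\tP$ are constant along $M$. By \eqref{Eq.Induction} at the generic points, all their $\ell_M$-th roots belong to $\La$. So $\ell_M\le|\La|$, and every $\la$ to which a point of $M$ contributes lies in $\La$. The total contribution of $M$ is therefore $-\chi_M\int_{M/\C^*}\ell$. By the claim and part 3 of Lemma \ref{Thm.Estimates}, this is a bounded multiple of $\ell_M$.
\end{itemize}
Hence the average of $\eu(\cP_\la)$ over $\la\in\La$ is bounded. This finishes the proof.
\end{proof}

\subsection{The bound on the Milnor number} Only now do we use the vanishing rates.

\begin{Lemma}\label{Thm.Rate}
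Put $\mu=\mu(X)$, $\mu'=\mu'(X)$ and $s:=\frac{\mu}{\mu'(\mu'+1)}$. Suppose $s>1$. Then for each small $t>0$ there is a sphere $S_t\subset X$ with the following properties.
\begin{itemize}
\item It lies at distance comparable to $t$ from $o$, and has inner diameter $O(t^s)$.
\item It is not null-homologous in the inner ball of radius $t/2$ around any of its points.
\end{itemize}
\end{Lemma}
\begin{proof}
Take generic coordinates $(x_0,x')$, and a Milnor ball $B'$ for $f(0,x')$. The polar curve $\Gamma=\{\partial_{x'}f=0\}$ is reduced and transversal to $V(x_0)$. Moreover, $(\Gamma\cdot V(x_0))=\mu'$ and $(\Gamma\cdot X)=\mu+\mu'$, \cite{Teissier73}. So the function $g:=f(t,\cdot)$ has $\mu'$ Morse points $p_i=O(t)$ in $B'$, with non-zero critical values. The critical value $v=g(p_1)$ of smallest modulus satisfies $|v|=O(t^{\mu/\mu'})$.

The map $(x_0,\partial_{x'}f)$ is finite of degree $\mu'$. For a linear form $l$ of norm one, its characteristic polynomial with respect to this map gives
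\[\prod_i|l(x'-p_i)|\le C\,|\nabla g(x')|.\]
For each $x'$ one can choose $l$ so that $|l(x'-p_i)|$ is uniformly comparable to $|x'-p_i|$, for all $i$. Hence $|\nabla g(x')|\ge\kappa\min_i|x'-p_i|^{\mu'}$, with $\kappa>0$ independent of $t$.

Let $S_t\subset g^{-1}(0)$ be the vanishing sphere of $p_1$ over the segment $[0,v]$. Its points are joined to $p_1$ by gradient trajectories of $\mathrm{Re}(\bar vg)$. Along each of them $\int|\nabla g|\,|dx'|=|v|$. Suppose a trajectory reaches the distance $R$ from $p_1$. Then a part of it, of length at least $R/2$, stays at distance at least $R/(4\mu')$ from all the $p_i$. So $R^{\mu'+1}=O(|v|)$, that is, $R=O(t^s)$. As $S_t$ is connected, its inner diameter is $O(t^s)$, by \S\ref{Sec.Basics}.ii.

The fibre $g^{-1}(0)\cap B'$ is a Milnor fibre of $f(0,x')$, and $S_t$ belongs to a basis of its middle homology. The set $X\cap\{|x_0-t|\le t/2,\ x'\in B'\}$ is a trivial bundle over a disc, with this fibre. It contains the inner balls in question.
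\end{proof}

\begin{Theorem}\label{Thm.Main}
The Milnor number is bounded on each inner bi-Lipschitz class of isolated hypersurface singularities of dimension $n\ge2$. Each class contains only finitely many ambient bi-Lipschitz types, and hence finitely many embedded topological types.
\end{Theorem}
\begin{proof}
Fix a member $X_0=V(f_0)$ of the class. By the {\L}ojasiewicz inequality, $|\nabla f_0(x)|\ge|x|^\alpha$ near $o$, for some $\alpha\ge2$. So near each point $x\ne o$ the set $X_0$ is the graph of a $1$-Lipschitz function, over a ball of radius comparable to $|x|^\alpha$. Thus a subset containing $x$, of inner diameter $o(|x|^\alpha)$, can be contracted within the inner distance $O(|x|^\alpha)$.

This property is inner bi-Lipschitz invariant, so it holds for every $X$ in the class. Lemma \ref{Thm.Rate} then gives $s\le\alpha$, that is,
\[\mu(X)\le\alpha\cdot\mu'(X)\big(\mu'(X)+1\big).\]
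The right-hand side is bounded on the class, by Proposition \ref{Thm.Invariance} and Theorem \ref{Thm.Multiplicity}.

A germ with Milnor number $\mu$ is $(\mu+1)$-determined. So all the members of the class are defined, in suitable coordinates, by polynomials of bounded degree. Such germs have finitely many ambient bi-Lipschitz types, \cite{Mostowski}.
\end{proof}

\subsection{Examples and applications}

\subsubsection{Exotic Lipschitz structures} Theorem \ref{Thm.Main} immediately gives the following.

\begin{Corollary}\label{Thm.Exotic}
Let $X_1,X_2,\dots\subset(\C^{n+1},o)$ be isolated hypersurface singularities, homeomorphic to $(\R^{2n},o)$, with pairwise distinct embedded topological types, $n\ge3$. Then each inner Lipschitz type occurs in this sequence only finitely many times.
\end{Corollary}

\begin{Example}
Let $g(x_2,\dots,x_n)$, $n\ge3$, be any germ with an isolated critical point. Take distinct primes $p_0,p_1$ that do not divide the orders of its monodromy eigenvalues. Put $f=x_0^{p_0}+x_1^{p_1}+g$. Every monodromy eigenvalue of $f$ has order divisible by $p_0p_1$. So the characteristic polynomial takes the value $\pm1$ at $1$, and $\Link[V(f)]$ is a topological sphere, \cite[\S8]{Milnor}.

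Any family of such germs with unbounded Milnor number gives infinitely many exotic Lipschitz structures on $(\R^{2n},o)$. The families of \cite{KM} are weighted-homogeneous, whereas here $g$ is arbitrary.
\end{Example}

\subsubsection{Metrically conical germs}

\begin{Corollary}\label{Thm.IMC}
Fix a closed manifold $L$ of dimension $2n-1\ge3$. The IMC isolated hypersurface singularities with link diffeomorphic to $L$ have finitely many embedded topological types.
\end{Corollary}
\begin{proof}
The metric cones over diffeomorphic closed Riemannian manifolds are bi-Lipschitz homeomorphic. So these germs lie in one inner class, and Theorem \ref{Thm.Main} applies.
\end{proof}

\subsubsection{The assumptions cannot be dropped}

\begin{Example}\label{Ex.Sharpness}
In each of the following families the inner type is constant and the multiplicity is unbounded.
\begin{enumerate}[\bf i.]
\item The plane branches $V(y^k-x^{k+1})$. So $n\ge2$ is needed.
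\item Their products with $\C^{n-1}$. These are non-normal hypersurfaces of dimension $n$.
\item The cones over $\PP^1\times\PP^1$ embedded by $\mathcal O(2,2k+1)$. These are normal isolated singularities, and their links are diffeomorphic to $S^2\times S^3$, \cite{BFSV}.
\end{enumerate}
\end{Example}

\begin{thebibliography}{99}
\bibitem{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, {\em Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem{BL} A.~Bernig, A.~Lytchak, {\em Tangent spaces and Gromov--Hausdorff limits of subanalytic spaces}, J. Reine Angew. Math. 608 (2007).
\bibitem{BF} L.~Birbrair, A.~Fernandes, {\em Inner metric geometry of complex algebraic surfaces with isolated singularities}, Comm. Pure Appl. Math. 61 (2008).
\bibitem{BFGO} L.~Birbrair, A.~Fernandes, V.~Grandjean, D.~O'Shea, {\em Choking horns in Lipschitz geometry of complex algebraic varieties}, with an appendix by W.~D.~Neumann, J. Geom. Anal. 24 (2014).
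\bibitem{BFSV} L.~Birbrair, A.~Fernandes, J.~E.~Sampaio, M.~Verbitsky, {\em Multiplicity of singularities is not a bi-Lipschitz invariant}, Math. Ann. 377 (2020).
\bibitem{BNP} L.~Birbrair, W.~D.~Neumann, A.~Pichon, {\em The thick-thin decomposition and the bilipschitz classification of normal surface singularities}, Acta Math. 212 (2014).
\bibitem{Bredon} G.~E.~Bredon, {\em Introduction to compact transformation groups}, Academic Press, 1972.
\bibitem{BMM} J.~Brian\c{c}on, Ph.~Maisonobe, M.~Merle, {\em Localisation de syst\`emes diff\'erentiels, stratifications de Whitney et condition de Thom}, Invent. Math. 117 (1994).
\bibitem{Brieskorn} E.~Brieskorn, {\em Beispiele zur Differentialtopologie von Singularit\"aten}, Invent. Math. 2 (1966).
\bibitem{DK} D.~D'Acunto, K.~Kurdyka, {\em Bounds for gradient trajectories and geodesic diameter of real algebraic sets}, Bull. London Math. Soc. 38 (2006).
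\bibitem{FMS} A.~Fernandes, D.~L.~Medeiros, J.~E.~Sampaio, {\em The weights of Brieskorn--Pham singularities are abstract bi-Lipschitz invariants}, arXiv:2612.17798.
\bibitem{MD} J.~Fern\'andez de Bobadilla, S.~Heinze, M.~Pe Pereira, J.~E.~Sampaio, {\em Moderately discontinuous homology}, Comm. Pure Appl. Math. 75 (2022).
\bibitem{Ginsburg} V.~Ginsburg, {\em Characteristic varieties and vanishing cycles}, Invent. Math. 84 (1986).
\bibitem{Hormander} L.~H\"ormander, {\em An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.
\bibitem{KS} M.~Kashiwara, P.~Schapira, {\em Sheaves on manifolds}, Springer, 1990.
\bibitem{KM} D.~Kerner, R.~Mendes, {\em Fast vanishing cycles on perturbations of complex weighted-homogeneous complete intersection germs}, arXiv:2311.13423.
\bibitem{KM2} D.~Kerner, R.~Mendes, {\em Detecting fast vanishing loops in complex-analytic germs (and detecting germs that are inner metrically conical)}, arXiv:2404.16968.
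\bibitem{Laufer} H.~B.~Laufer, {\em The multiplicity of isolated two-dimensional hypersurface singularities}, Trans. Amer. Math. Soc. 302 (1987).
\bibitem{MS} L.~Maxim, J.~Sch\"urmann, {\em Constructible sheaf complexes in complex geometry and applications}, arXiv:2105.13069.
\bibitem{Milnor} J.~Milnor, {\em Singular points of complex hypersurfaces}, Ann. of Math. Studies 61, 1968.
\bibitem{Mostowski} T.~Mostowski, {\em Lipschitz equisingularity}, Dissertationes Math. 243 (1985).
\bibitem{NP} W.~D.~Neumann, A.~Pichon, {\em Lipschitz geometry does not determine embedded topological type}, arXiv:1506.03841.
\bibitem{Nori} M.~V.~Nori, {\em Constructible sheaves}, in: Algebra, arithmetic and geometry (Mumbai, 2000), Tata Inst. Fund. Res., 2002.
\bibitem{Sampaio16} J.~E.~Sampaio, {\em Bi-Lipschitz homeomorphic subanalytic sets have bi-Lipschitz homeomorphic tangent cones}, Selecta Math. 22 (2016).
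\bibitem{Sampaio26} J.~E.~Sampaio, {\em The metric Zariski multiplicity conjecture in dimension 4}, arXiv:2610.41954.
\bibitem{Teissier73} B.~Teissier, {\em Cycles \'evanescents, sections planes et conditions de Whitney}, Ast\'erisque 7--8 (1973).
\bibitem{Teissier77} B.~Teissier, {\em Vari\'et\'es polaires I. Invariants polaires des singularit\'es d'hypersurfaces}, Invent. Math. 40 (1977).
\bibitem{Verdier} J.-L.~Verdier, {\em Sp\'ecialisation de faisceaux et monodromie mod\'er\'ee}, Ast\'erisque 101--102 (1983).
\end{thebibliography}
\end{document}
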